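\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools,hyperref}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\sO}{\mathcal O}
\newcommand{\sL}{\mathcal L}
\newcommand{\sE}{\mathcal E}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\II}{\mathbf I}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ch}{Ch}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{theoremR}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setting}[theorem]{Setting}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Chow stability of normal crossing varieties]{Lech--Mumford inequalities and Chow stability of normal crossing varieties}
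\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a finite numerical criterion for asymptotic Chow stability of a canonically polarized variety with simple normal crossings, in every dimension and with any number of branches through a point. For the special fiber of a semistable degeneration there is one inequality for each union of components, and the criterion is necessary and sufficient apart from the cases of equality. In particular, every simple normal crossing hypersurface with ample canonical class is asymptotically Chow stable. The proof rests on a sharp Lech--Mumford inequality for log smooth projective pairs, which we obtain from the Frobenius map.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Overview}
A Noetherian local ring $R$ of dimension $d$ is \emph{semistable} if
\[
\operatorname{e}(I)\leq (d+1)!\,\ell(R[[t]]/I)
\]
for all ideals $I\subset R[[t]]$ of finite colength. Mumford introduced this strengthening of Lech's inequality in order to find out which singular varieties appear when moduli spaces are compactified by Geometric Invariant Theory.

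\begin{theoremR}[{\cite[Proposition 3.12]{Mumford}}]
The local rings at the closed points of an asymptotically Chow semistable variety are semistable.
\end{theoremR}

Ma and Smirnov recently placed this condition among the singularities of the Minimal Model Program; see also \cite{ChenLiu} for subsequent work.

\begin{theoremR}[{\cite[Theorems A and D]{MS}}]
Simple normal crossings are semistable. A semistable $\mathbb Q$-Gorenstein singularity over $\mathbb C$ that satisfies $(\mathrm S_2)$ and $(\mathrm G_1)$ is semi-log canonical.
\end{theoremR}

Behind both theorems lies a global question: which semi-log canonical varieties with ample canonical class are asymptotically Chow stable? By a theorem of Wang and Xu \cite{WX}, this also decides whether the pluricanonical GIT limits of a family eventually stop changing. Stability is known for stable curves \cite{Mumford}, for surfaces with rational double points \cite{Gie77}, and for smooth varieties \cite{Donaldson}. The unstable varieties in \cite{Odaka,WX} are detected by Mumford's local condition. For related polarized problems, see the work of Li on K3 surfaces \cite{Li} and of J.~Sun on almost balanced embeddings of pairs \cite{Sun17}. Sun has also described limits of projective embeddings along normal crossing degenerations \cite{Sun26}.

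In this paper we treat simple normal crossings of arbitrary dimension and depth. The local condition holds for all of them, and we show that what remains is a finite list of inequalities between Chern numbers.

\subsection*{Detailed results}
Let $X$ be a connected complex projective variety of dimension $n\geq2$ with simple normal crossings. Thus its components are smooth, and it is \'etale locally of the form $x_0\cdots x_k=0$. Assume that $K=K_X$ is ample.

For a union of components $X'$, let $\chi_2(X')/(n-2)!$ be the coefficient of $m^{n-2}$ in $\chi(X',mK)$. If $X'$ is nonempty and proper, let $X''$ be the union of the other components, let $\Delta=X'\cap X''$, and put
\[
\beta(X')\coloneqq \chi_2(X')-\frac{K^n\cdot X'}{K^n\cdot X}\,\chi_2(X)
+\frac{n}{4(n-1)}K^{n-1}\cdot\Delta+\frac16K^{n-2}\cdot\Delta^2 .
\]
Here $\Delta^2$ is computed on $X''$, where $\Delta$ is Cartier. A \emph{double component} is a connected component $Z$ of the intersection of two components of $X$. The sheaf $T^1=\mathcal Ext^1(\Omega_X,\sO_X)$ restricts to a line bundle on $Z$, and we put
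\[
\theta(Z)\coloneqq K^{n-2}\cdot Z\cdot\Big(\frac{K}{2(n-1)}+\frac{T^1}{6}\Big).
\]

\begin{theoremx}\label{thm A}
Let $X$ be as above.
\begin{enumerate}
\item If $\beta(X')>0$ for all $X'$ and $\theta(Z)>0$ for all $Z$, then $(X,mK)$ is Chow stable for all $m\gg0$.
\item If $\beta(X')<0$ for some $X'$, or $\theta(Z)<0$ for some $Z$ that meets no third component, then $(X,mK)$ is Chow unstable for all $m\gg0$.
\end{enumerate}
\end{theoremx}

The conditions on $\theta$ hold automatically in a semistable degeneration. This leaves a higher dimensional counterpart of Gieseker's basic inequality for subcurves \cite{Gie82}.

\begin{theoremx}\label{thm B}
Suppose that $X$ is the special fiber of a projective family $\mathcal X$ over a smooth curve, with smooth general fiber. Suppose that $\mathcal X$ is smooth at the generic point of every double component.
\begin{enumerate}
\item If all $\beta(X')$ are positive, then $X$ is the Chow stable limit of the $m$-canonical models for every $m\gg0$.
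\item If some $\beta(X')$ is negative, then the canonically polarized family has no asymptotically Chow semistable limit.
\end{enumerate}
\end{theoremx}

Both alternatives occur. For instance, every simple normal crossing hypersurface of degree at least $n+3$ in $\PP^{n+1}$ is asymptotically Chow stable (Proposition~\ref{prop: hypersurface}). This includes general arrangements of at least $n+3$ hyperplanes.

We do not decide the cases of equality, nor the case where the only failing inequality is $\theta(Z)>0$ for a $Z$ that meets a third component. We also do not treat other semi-log canonical singularities.

Part (2) of Theorem~\ref{thm A} is a Chow slope computation of the kind introduced by Ross and Thomas \cite{RT}. The content is in part (1), where the group and the set of weights both grow with $m$. We order the components at random, which reduces the problem to an inequality on each component (Theorem~\ref{thm: log LM}). To prove it we globalize the proof of Lech's inequality from the containment $I^{[q]}\subseteq I^q$, which underlies \cite{HMQS}. The rounding that we use is Lov\'asz's \cite{Lovasz}, and Lemma~\ref{lem: split}(1) is a logarithmic form of the Lipman--Sathaye theorem \cite{LS}. The error terms are controlled by Green's restriction theorem \cite{Green} and by the energy estimates of \cite{BHJ,BJ}.

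\subsection*{Notations and Conventions}
We work over $\mathbb C$ unless we say otherwise, and write line bundles additively. The constants $C$, the symbols $O$ and $o$ as $m\to\infty$, and the condition $m\gg0$ depend on the variety and the fixed line bundles in question. \emph{They never depend on the flag ideal.} General choices, and limits as $q\to\infty$, may depend on everything chosen before. Serre vanishing for fixed twists of $mH$, with $H$ ample, is used without comment.

\section{Preliminaries}

\subsection{Weights and flag ideals}
A \emph{weight} on a finite dimensional vector space $V$ is a function $h\colon V\to\mathbb R_{\geq0}$ such that $\{h\leq\lambda\}$ is a subspace for every $\lambda\geq0$. Its total is
\[
w(V,h)\coloneqq\int_0^\infty\codim\{h\leq\lambda\}\,d\lambda=\min_{\text{bases }(e_i)}\sum h(e_i).
\]
Subspaces and quotients inherit weights, and
\[
w(V)=w(U)+w(V/U),\qquad w(U+U')\leq w(U)+w(U').
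\]
So a linear map $\varphi$ that does not increase weights satisfies $w(V)\geq w(\ker\varphi)+w(\operatorname{im}\varphi)$. Two flags always have a common adapted basis, and therefore
\begin{equation}\label{eq: convex}
h\leq(1-s)h_0+sh_1\ \Longrightarrow\ w(V,h)\leq(1-s)w(V,h_0)+s\,w(V,h_1).
\end{equation}

Let $Y$ be reduced and projective of pure dimension $d\geq1$. A \emph{flag ideal} is an ideal $\fa=\sum_{j\geq0}I_jt^j\subseteq\sO_Y[t]$ containing a power of $t$. It gives a weight $h_\fa(s)=\min\{j: s\in I_j\}$ on the sections of any line bundle. Conversely, let $M$ be very ample. An integral weight $h$ on $H^0(M)$ \emph{generates} the flag ideal for which $I_j$ is the base ideal of $\{h\leq j\}$, and then $h_\fa\leq h$. We call such flag ideals \emph{$M$-generated}.

Let $E$ be the divisor defined by $\fa$ on its normalized blowup over $Y\times\PP^1$. If $M-E$ is nef over $\PP^1$, as it is when $\fa$ is $M$-generated, put
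\[
v=v(M,\fa)\coloneqq-\frac{(M-E)^{d+1}}{(d+1)!},\qquad v'(A)\coloneqq-\frac{A\cdot(M-E)^d}{d!}.
\]
These definitions extend to real classes $M$ and to formal products $\fa^{1-s}\fb^s$. The images in $Y$ of the components of $E$ are the \emph{centers} of $\fa$. If a reduced Cartier divisor $G$ contains no center, then $v(M|_G,\fa|_G)=v'(G)$.

For a local section $s$ of a line bundle, let $h_q(s)$ be the least $\lambda\geq0$ such that
\[
\nu(s)+q\lambda\,\nu(t)\geq q\,\nu(\fa)\quad\text{for all Rees valuations $\nu$ of $\fa$.}
\]
By finiteness of the normalized Rees algebra, $qh_q-h_{\fa^q}$ is bounded independently of $q$. Thus \cite[Proposition 2.6]{Mumford} gives, for $M$-generated $\fa$ and in any characteristic,
\begin{equation}\label{eq: limit}
v(M,\fa)=\lim_{q\to\infty}q^{-d}\,w(H^0(qM),h_q).
\end{equation}

\begin{theorem}[{\cite[Theorem 2.9]{Mumford}}]\label{thm: HM}
Let $L$ be very ample on a reduced projective $X$ of pure dimension $n$, and set $\kappa=n!\,h^0(L)/L^n$. Then $(X,L)$ is Chow stable (resp.\ semistable) if and only if
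\[
\Ch(h)\coloneqq w(H^0(L),h)-\kappa\,v(L,\fa)
\]
is positive (resp.\ nonnegative) for each nonzero integral weight $h$ that vanishes on some nonzero section. Here $\fa$ is generated by $h$.
\end{theorem}

\subsection{Convexity of the multiplicity}
Let $Y$ be smooth and $M$ ample. Consider flag ideals $\fa,\fb$ whose divisors $E,E'$ on a common blowup make $M-E$ and $M-E'$ nef over $\PP^1$. Their Aubin functional is
\[
\II(\fa,\fb)\coloneqq(E-E')\cdot\big((M-E)^d-(M-E')^d\big)/d!.
\]
It does not change when $\fa$ is multiplied by a power of $t$ on a component of $Y$.

\begin{lemma}\label{lem: energy}
There are positive constants $c_d,C_d$, depending only on $d$, with the following properties.
\begin{enumerate}
\item The function $s\mapsto v(M,\fa^{1-s}\fb^s)$ is convex on $[0,1]$, and
\[
\int_0^1v(M,\fa^{1-s}\fb^s)\,ds\leq\frac{v(M,\fa)+v(M,\fb)}2-c_d\,\II(\fa,\fb).
\]
\item Adding a nef class to $M$ does not decrease $v$, and $v(\lambda M,\fa)\leq\lambda^dv(M,\fa)$ for $\lambda\geq1$. Also $v'(A)\geq0$ for nef $A$, and $v'(M)\leq dv$.
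\item If $Y$ is connected and $I_0\neq0$, then $\II(\fa,(1))=(d+1)v-v'(M)\geq(1+1/d)v$.
\item $0\leq\II(\fa,\mathfrak c)\leq C_d\big(\II(\fa,\fb)+\II(\fb,\mathfrak c)\big)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call the function in (1) $\phi$. By the Hodge index theorem for a fiber, $\phi''\geq0$. The error in the trapezoid rule is $\frac12\int_0^1s(1-s)\phi''$. This is at least $c_d\int_0^1\phi''=c_d\II(\fa,\fb)$, since $\phi''$ is a nonnegative polynomial of degree less than $d$.

For (2), use
\[
(d+1)!\,v=\sum_iE\cdot(M-E)^i\cdot M^{d-i},
\]
the analogous formula for $v'$, and the convexity of $s\mapsto v(M,\fa^s)$. The inequality in (3) is \cite[Proposition 7.8]{BHJ}. Part (4) is the quasi-triangle inequality of \cite[Section 3]{BJ}, which goes back to \cite{BBEGZ}.
\end{proof}

In particular, if $M=mH$, then $v'(A)=O(v/m)$ for every fixed class $A$.

\subsection{Restriction and slicing}
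Both lemmas below hold over any algebraically closed field.

\begin{lemma}\label{lem: Green}
Let $Y$ be projective of dimension $d$ and let $A$ be very ample. Suppose that $M-kA$ is $0$-regular with respect to $A$ for some $k\geq1$. For a subspace $U\subseteq H^0(M)$ and a general $a\in H^0(A)$,
\[
\codim\big(U+aH^0(M-A)\big)\leq\frac dk\codim U.
\]
\end{lemma}
\begin{proof}
Choose $d+1$ sections of $A$ with no common zero, and let $P$ be the polynomial ring on them. By regularity $H^0(M)/U$ is a quotient of a sum of copies of $P_k$. Filtering by the summands reduces us to a subspace $U\subseteq P_k$.

By Green's theorem \cite{Green}, \cite[Theorem 4.2.12]{BH}, the left side is at most its value for the lex segment of the same dimension and the last variable $x_d$. The set of monomials outside a lex segment is closed under replacing one factor by $x_d$. By double counting, its density among the monomials of $x_d$-degree $j$ is nondecreasing in $j$. Hence at most a fraction $d/(k+d)$ of its elements are free of $x_d$.
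\end{proof}

For an ideal sheaf $I$, let $r_I(M)$ be the codimension of $H^0(I\otimes M)$ in $H^0(M)$. A general $a$ is a nonzerodivisor modulo $I$, so the lemma gives
\begin{equation}\label{eq: Lip}
(1-d/k)\,r_I(M)\leq r_I(M-A)\leq r_I(M).
\end{equation}
Consequently $r_I(mH+A_0)=(1+O(1/m))\,r_I(mH)$ for fixed $A_0$ and ample $H$, uniformly in $I$.

The next lemma is a global form of \cite[Proposition 4.3]{Mumford}.

\begin{lemma}\label{lem: slice}
Let $G$ be a smooth divisor on a smooth $Y$ of dimension $d\geq2$. Suppose that $M$ and $M-G$ are very ample and $H^1(M-G)=H^1(M-2G)=0$. Let $\fa$ be $M$-generated. For $l=0,1$, let $\fa_l$ be the flag ideal on $G$ generated by the weight that $h_\fa$ induces on the subquotient $H^0(G,M-lG)$ of $H^0(M)$. Then for $0<y\leq1$,
\[
\limsup_{q\to\infty}q^{-d}\,w\left(\frac{H^0(qM)}{H^0(qM-\lceil qy\rceil G)},h_q\right)\leq\int_0^yv\big((M-sG)|_G,\fa_0^{1-s}\fa_1^s\big)\,ds.
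\]
\end{lemma}
\begin{proof}
Choose an integer $T$ larger than all the weights. Let
\[
W_l\subseteq H^0\big(G\times\PP^1,(M-lG)\boxtimes\sO(T)\big)
\]
be spanned by the $st^e$ with $s$ of weight at most $e$. Filter the quotient by the order $j$ of vanishing along $G$. The coefficients of $t^e$ in $W_0^{q-j}W_1^j$ have weight at most $e/q$ in the $j$th graded piece. So the total weight of this piece is at most $1/q$ times the codimension of $W_0^{q-j}W_1^j$ in the complete linear system.

Each $W_l$ defines a birational map. The Hilbert polynomial of the bigraded algebra $\bigoplus W_0^aW_1^b$ therefore shows that this codimension is
\[
q^d\,v\big((M-sG)|_G,\fa_0^{1-s}\fa_1^s\big)+O(q^{d-1}),\qquad s=j/q,
\]
once $j$ and $q-j$ exceed a constant. Now sum over $j$.
\end{proof}

\section{Estimates via Frobenius}

\subsection{The averaged colength}

\begin{setting}\label{setting}
Let $Y$ be smooth and projective of pure dimension $d\geq1$, with an ample line bundle $H$. Let $D=D_1+\dots+D_r$ be a simple normal crossing divisor, where each $D_i$ is smooth but possibly disconnected. Fix a flag ideal $\fa$. For $S\subseteq\{1,\dots,r\}$ put $D_S=\sum_{i\in S}D_i$ and
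\[
c_S(M)\coloneqq w\big(H^0(M-D_S),h_\fa\big),
\]
where $H^0(M-D_S)$ has the weight of a subspace of $H^0(M)$. Let $\tau,\alpha_1,\dots,\alpha_r$ be independent and uniform on $[0,1]$, and set
\[
S=\{i:\alpha_i>\tau\},\qquad \bar c(M)\coloneqq\EE\,c_S(M).
\]
We write $c=c_\emptyset$. Note that $\bar c\leq c\leq(r+1)\bar c$.
\end{setting}

All these numbers add over the components of $Y$, and empty $D_i$ may be discarded. So we assume in this section that $Y$ is connected and no $D_i$ is empty.

Fix $k\gg0$. Choose general divisors $B_{0,0},B_{0,1},\dots\in|kH|$ whose equations form a basis of $H^0(kH)$. For each $i\geq1$, choose general divisors $B_{i,0},\dots,B_{i,d}\in|kH-D_i|$. Let $B$ be the sum of all of these and let $\Sigma=D+B$. Then $\Sigma$ has simple normal crossings and $K_Y+\Sigma$ is very ample. Put $D_0=0$, and let $\Lambda$ be the lattice of principal divisors with basis
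\[
D_i+B_{i,l}-B_{0,0},\qquad(i,l)\neq(0,0).
\]
For $\xi\in\Lambda_{\mathbb R}/\Lambda$, write its fractional part as $\{\xi\}=\sum\alpha_iD_i+\sum\xi_{i,l}B_{i,l}$. Define line bundles
\[
\sL_\xi=\sO(\lfloor\xi\rfloor),\qquad A=A_{\xi,S}=-\sL_\xi-D_S\equiv\{\xi\}-D_S.
\]
They fall into finitely many isomorphism classes. If $\xi\neq0$, then $\sum\xi_{i,l}$ is a positive integer. So $A$ is numerically a positive multiple of $kH$ plus a combination of the $D_i$ with coefficients bounded by $d+2$. Since $k\gg0$, it is very ample.

Take $\xi$ uniformly distributed and independent of $\tau$. The $\alpha_i$, together with any one $\xi_{i,l}$, are then independent and uniform. This defines a random pair $(S,A)$, with $S$ as in Setting~\ref{setting}, whose law does not depend on the choice of the members $B_{i,l}$. The expectation of $1_{i\notin S}(\alpha_j-1_{j\in S})$ is $\frac16$ for $j=i$ and $\frac14-\frac16$ for $j\neq i$. Hence
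\begin{equation}\label{eq: moments}
\EE A\equiv\frac B2,\qquad\EE\big[(1_{i\notin S}-\tfrac12)A\big]\equiv\frac{D+D_i}{12}.
\end{equation}

\begin{proposition}\label{prop: crude}
Fix a line bundle $A_0$ and let $M=mH+A_0$ with $m\gg0$. Every $M$-generated flag ideal satisfies $\bar c(M)\geq(1-C/m)\,v(M,\fa)$.
\end{proposition}

\begin{remark}\label{rmk: generic}
We will also apply this to $(G,D|_G)$ for a general member $G$ of a very ample linear system. The constant can be taken independent of $G$. Indeed, apply the proposition to the geometric generic member, whose ground field is isomorphic to $\mathbb C$. The numbers involved are the same for a general member.
\end{remark}

\begin{proposition}\label{prop: sharp}
Let $d\geq2$ and $L=mH$. Every $L$-generated flag ideal satisfies
\[
\EE\,c_S(L-A)\geq v-\tfrac12v'(K_Y+\Sigma)-o\big(c(L)/m\big).
\]
\end{proposition}

\subsection{Split subsheaves of the Frobenius pushforward}
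We identify an element of $\Lambda$ with a rational function having that divisor. The forms $d\log u$ with $u\in\Lambda$ generate $\Omega_Y(\log\Sigma)$. Indeed, those coming from the coordinate hyperplanes $B_{0,l}$ generate $\Omega_Y(\log\sum_lB_{0,l})$. The other residues can be prescribed freely at any point, because $B_{i,0},\dots,B_{i,d}$ have no common point.

For $x_1,\dots,x_d,g\in\Lambda$, let $R$ be the zero divisor of
\[
\omega=d\log x_1\wedge\dots\wedge d\log x_d\in H^0(K_Y+\Sigma),
\]
and let $\rho$ be its equation. Call a point $y\in R$ \emph{good} if:
\begin{enumerate}
\item[(a)] the matrix of orders of the $x_i$ along the branches of $\Sigma$ at $y$ has rank equal to the number of branches;
\item[(b)] the common kernel of the $d\log x_i$ in $T_Y(-\log\Sigma)|_y$ is spanned by one vector $\partial$, and $\partial\rho\neq0$ and $\partial\log g\neq0$.
\end{enumerate}
These are open conditions.

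\begin{lemma}\label{lem: position}
Given finitely many subvarieties $V\subseteq Y$, we can choose $B$ and $x_1,\dots,x_d,g$ so that $R$ contains no $V$ and every component of every $R\cap V$ contains a good point.
\end{lemma}
\begin{proof}
The conditions make sense for $(x,g)\in\Lambda_{\mathbb C}^{d+1}$, in which $\Lambda^{d+1}$ is Zariski dense. Since our forms generate $\Omega_Y(\log\Sigma)$, the locus $\{\omega(y)=0\}$ is an irreducible hypersurface in $V\times\Lambda_{\mathbb C}^{d+1}$. It is therefore enough to find one good point on it whenever $\dim V>0$.

Fix a general $y\in V$. The stratum of $D$ through $y$ has positive dimension. For a general $B$, the point $y$ is not on $B$, and the logarithms of the functions $B_{0,l}-B_{0,0}$ span the $2$-jets at $y$ modulo constants. Take coordinates $z_1,\dots,z_e,y_1,\dots,y_{d-e}$ at $y$ with $D=\{z_1\cdots z_e=0\}$. We may arrange that, to first order at $y$, the $d\log x_i$ are
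\[
d\log z_1,\dots,d\log z_e,\ d(y_1^2),\ dy_2,\dots,dy_{d-e},
\]
and that $d\log g=dy_1$. Then $y$ is good.
\end{proof}

Fix $\fa$. Apply the lemma to $Y$, the centers of $\fa$, and the components of the supports of all $\mathcal Ext^e(\sO_Y/I_j,\sO_Y)$. Then $R$ is reduced and $\rho$ is a nonzerodivisor modulo each $I_j$. An associated point of $\sO_R/I_j\sO_R$ of codimension $e+1$ in $Y$ lies in the support of $\mathcal Ext^e(\sO_Y/I_j,\sO_Y)$, which has codimension at least $e$. So it is a generic point of some $R\cap V$. Hence \emph{all associated points of $\sO_R$ and of the $\sO_R/I_j\sO_R$ are good}.

Now spread out these data and pass to a general geometric fiber of characteristic $p>2$. This preserves the properties just listed, the intersection numbers, and any finite list of numbers $c_S(M)$ and $r_I(M)$. Let $q=p^e$ and let $F$ be the $e$th iterate of Frobenius.

For $\xi=\frac1q\operatorname{div}u\in\frac1q\Lambda/\Lambda$, the map $s\mapsto s^qu$ identifies $\sL_\xi$ with $Q^qu\cap\sO_Y\subseteq F_*\sO_Y$, where $Q$ is the function field. Since $\omega\neq0$, the $x_i$ are a $p$-basis of $Q$. Thus the $\frac1q\operatorname{div}x_i$ generate a subgroup of order $q^d$, and each of its cosets $\sigma$ gives a subsheaf of full rank
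\[
\sE_\sigma=\bigoplus_{\xi\in\sigma}\sL_\xi\subseteq F_*\sO_Y.
\]
Write $\sigma'=\sigma+\frac1q\operatorname{div}g$.

\begin{lemma}\label{lem: split}
For every coset $\sigma$,
\begin{enumerate}
\item $\sE_\sigma$ contains $F_*\sO_Y(-qR)$;
\item $\sE_\sigma+\sE_{\sigma'}=F_*\sO_Y$ at every good point.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\frac1q\operatorname{div}u\in\sigma$.

(1) Locally write $\omega=\rho\omega_0$, and let $\mathsf C$ be the $e$-fold Cartier operator. In the decomposition $Q=\bigoplus_\gamma Q^qux^\gamma$, the components of $\rho^qs$ are
\[
ux^\gamma\big(\mathsf C(su^{-1}x^{-\gamma}\omega)/\omega_0\big)^q.
\]
The operator $\mathsf C$ preserves regular forms. It takes a logarithmic form of order $k$ along a component of $\Sigma$ to one of order at least $k/q$. So if $s$ is regular, these components are regular in codimension one, and hence regular.

(2) By (a), we can multiply $u$ and $g$ by monomials in $x$ and by $q$th powers to make them units at $y$. This does not change $\partial\log g$. The two stalks are then $u\mathcal A$ and $ug\mathcal A$, where $\mathcal A$ is the stalk for the trivial coset, a ring between $\sO_{Y,y}^q$ and $\sO_{Y,y}$.

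By (a) again, $\mathcal A$ contains equations $z_i$ of the branches of $\Sigma$ and units $y_l$ such that the $d\log z_i$ and $d\log y_l$ form a basis of the $\mathbb F_p$-span of the $d\log x_i$. On the stratum $\{z=0\}$, the function $\rho$ is the Jacobian of the $y_l$ up to a unit. Condition (b) now says that $\sO_{Y,y}/(z_i,\,y_l-y_l(y))$ has length two and is spanned by $1$ and $g$. Nakayama's lemma over $\mathcal A$ gives $\mathcal A+g\mathcal A=\sO_{Y,y}$.
\end{proof}

\subsection{Proofs of the estimates}

\begin{proof}[Proof of Proposition~\ref{prop: crude}]
For $\alpha\in[0,1]^r$, define a weight on $H^0(M+\sL_\xi)$ by
\[
h^\alpha(s)=\max\Big\{0,\ \max_\nu\frac{\nu(\fa)-\nu(s)-\sum\alpha_i\nu(D_i)}{\nu(t)}\Big\},
\]
where $\nu$ runs over the Rees valuations of $\fa$. It is convex in $\alpha$, and by \eqref{eq: convex} so is its total. At the indicator vector of $S$, the total is at most $c_S(M-A_{\xi,S})$.

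Take $\alpha$ to be the vector of coefficients of the $D_i$ in $\{\xi\}$. It is the mean over $\tau$ of the indicator vector of $\{i:\alpha_i>\tau\}$. The image of $s$ in $H^0(qM)$ has divisor $q\operatorname{div}s+q\{\xi\}$, so its $h_q$-weight is at most $h^\alpha(s)$. Thus the image of $H^0(M+\sL_\xi)$ has total weight at most $\EE_\tau\,c_S(M-A_{\xi,S})$. Put $U_\sigma=H^0(M\otimes\sE_\sigma)\subseteq H^0(qM)$. Averaging over $\xi$ gives
\begin{equation}\label{eq: Jensen}
\EE\,c_S(M-A)\geq\limsup_{q\to\infty}q^{-d}\operatorname*{avg}_\sigma w(U_\sigma,h_q).
\end{equation}

Since $A$ is very ample, the left side is at most $\bar c(M)$. By Lemma~\ref{lem: split}(1), $U_\sigma$ contains $\rho^qH^0(qM-qR)$. Multiplication by $\rho$ does not change $h_q$, because $R$ contains no center.

Choose $\epsilon>0$, depending only on the fixed classes, such that $M-(\epsilon m+1)R$ is ample for $m\gg0$. For $q\gg0$ we can apply \eqref{eq: Lip} repeatedly with the very ample class $R$ and $k=\lfloor\epsilon mq\rfloor$. We obtain, for every ideal $J$,
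\begin{equation}\label{eq: Lip q}
r_J(qM-jR)\geq(1-C/m)\,r_J(qM)\qquad(0\leq j\leq q),
\end{equation}
with $C=2d/\epsilon$. Apply this to the ideal sheaves $J_\lambda=\{h_q\leq\lambda\}$, integrate over $\lambda$, and use \eqref{eq: limit}.
\end{proof}

That proof discarded everything supported on $qR$. To reach the coefficient $\frac12$ we recover half of it, by pairing $\sigma$ with $\sigma'$.

\begin{proof}[Proof of Proposition~\ref{prop: sharp}]
Keep the notation, with $M=L$. By Proposition~\ref{prop: crude}, $v\leq2c(L)$.

\emph{Step 1: the sections on $qR$.} For $q\gg0$ let
\[
V=H^0(qL)/\rho^qH^0(qL-qR)=H^0\big(R,(L\otimes F_*\sO_Y)|_R\big).
\]
Define weights $h'\leq h''$ on $V$ by local membership in $J_\lambda+(\rho^q)$ and in $I_j^{[q]}+(\rho^q)$, respectively. Since $\rho$ is a nonzerodivisor modulo $J_\lambda$, filtering by powers of $\rho$ gives
\[
w(V,h')\geq\sum_{j<q}\int_0^\infty r_{J_\lambda+(\rho)}(qL-jR)\,d\lambda.
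\]
By \eqref{eq: Lip q}, and by \eqref{eq: limit} on $R$,
\begin{equation}\label{eq: on R}
\liminf q^{-d}w(V,h')\geq(1-C/m)\,v'(R).
\end{equation}

\emph{Step 2: two cosets nearly fill $V$.} Fix a line bundle $A_1$ such that all $\sL_\xi+A_1$ are globally generated and $A_1-K_Y-dR$ is ample. For $q\gg0$ the sheaf
\[
(F_*\sO_Y)^\vee\otimes A_1=F_*\sO_Y\big(K_Y+q(A_1-K_Y)\big)
\]
is $0$-regular with respect to $R$, hence globally generated. Choose general maps at the two ends of
\[
\sO(-A_1)^{\oplus q^d}\longrightarrow\sE_\sigma\oplus\sE_{\sigma'}\longrightarrow F_*\sO_Y\longrightarrow\sO(A_1)^{\oplus q^d}.
\]
By Lemma~\ref{lem: split}(2), the composite of the first two arrows is bijective at the associated points of $\sO_R$ and of the $\sO_R/I_j\sO_R$. So is the last arrow. Both maps therefore stay injective after tensoring with these sheaves.

Let $P\subseteq V$ be the image of $H^0(L-A_1)^{\oplus q^d}$, and put $r=\sum_jr_{I_j+(\rho)}$. Injectivity gives
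\[
w(P,h'')=q^dr(L-A_1),\qquad w(V,h'')\leq q^dr(L+A_1).
\]
Moreover $r(L)\leq c(L)-c(L-R)$. Applying \eqref{eq: Lip} to $r$ and then to $c$, in characteristic zero, we find
\[
w(V/P,h')\leq w(V/P,h'')\leq Cq^dc(L)/m^2.
\]
The image of $U_\sigma+U_{\sigma'}$ in $V$ contains $P$. Hence
\begin{equation}\label{eq: pair}
w(U_\sigma,h_q)+w(U_{\sigma'},h_q)\geq2w\big(H^0(qL-qR),h_q\big)+w(V,h')-\frac{Cq^dc(L)}{m^2}.
\end{equation}

\emph{Step 3: the sections vanishing on $qR$.} Fix $l\geq1$ and a general $G\in|lR|$, chosen before reduction modulo $p$. Let $\fa_0,\fa_1$ be as in Lemma~\ref{lem: slice}. Then $\fa_0=\fa|_G$, so $v(L|_G,\fa_0)=l\,v'(R)$. For $m$ large in terms of $l$, Proposition~\ref{prop: crude} on $G$ with empty boundary, Lemma~\ref{lem: energy}(2) and \eqref{eq: Lip} give
\[
v(L|_G,\fa_1)\leq2\big(c(L-G)-c(L-2G)\big)\leq Cl\,c(L)/m,
\]
where $C$ is independent of $l$. By Lemma~\ref{lem: energy}(1) and (2), the integrand in Lemma~\ref{lem: slice} is at most $l\,v'(R)+sCl\,c(L)/m$. Take $y=1/l$. The total weight of $H^0(qL-qR)$ is at least that of $H^0(qL-\lceil q/l\rceil G)$, so
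\[
\liminf q^{-d}w\big(H^0(qL-qR),h_q\big)\geq v-v'(R)-\frac{C\,c(L)}{lm}.
\]
Combine this with \eqref{eq: Jensen}, \eqref{eq: on R} and \eqref{eq: pair}. Since $l$ is arbitrary, the proposition follows.
\end{proof}

\section{A Lech--Mumford inequality for pairs}

\subsection{The statement}
Let $(Y,D)$ be as in Setting~\ref{setting}, with $Y$ connected of dimension $n\geq2$ and $H=K_Y+D$ ample. Let $L=mH$, and let $\fa$ be an $L$-generated flag ideal with $I_0\neq0$. For an irreducible component $Z$ of $D$, put
\[
a_Z\coloneqq\min\{j:I_j|_Z\neq0\},\qquad
\theta_Y(Z)\coloneqq H^{n-2}\cdot Z\cdot\Big(\frac H{4(n-1)}+\frac{D+Z}{12}\Big).
\]

\begin{theorem}\label{thm: log LM}
For every $\epsilon>0$ there is $\delta>0$ such that, for $m\gg0$ and all such $\fa$,
\[
\bar c(L)\geq\Big(1-\frac n{2m}+\frac\delta m\Big)v+\frac{m^{n-2}}{(n-2)!}\sum_Za_Z\big(\theta_Y(Z)-\epsilon\big).
\]
\end{theorem}

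The numbers $\theta_Y(Z)$ are optimal, as the following computation shows.

\begin{lemma}\label{lem: model}
Let $P\subseteq\{1,\dots,r\}$, $\Delta=D_P$ and $\fa=(\sO(-\Delta),t)$. Up to $O(m^{n-3})$,
\[
v=\frac{L^{n-1}\Delta}{2(n-1)!}-\frac{L^{n-2}\Delta^2}{6(n-2)!},\qquad
\bar c(L)=\Big(1-\frac n{2m}\Big)v+\frac{m^{n-2}}{(n-2)!}\sum_{Z\subseteq\Delta}\theta_Y(Z).
\]
\end{lemma}
\begin{proof}
The first formula follows from $n!\,v=\int_0^1(L^n-(L-s\Delta)^n)\,ds$. For the second, note that $c_S(L)=\chi(L-D_S)-\chi(L-D_{S\cup P})$. Put $\zeta_S=D/2-D_S$. Up to $O(m^{n-3})$ and a term independent of $S$, Riemann--Roch gives $\chi(L-D_S)=(L-H/2+\zeta_S)^n/n!$. We have $\EE\zeta_S=0$, $\EE\zeta_{S\cup P}=-\Delta/2$, and
\[
\EE\zeta_S^2=\frac{D^2}{12}+\sum_i\frac{D_i^2}6,\qquad
\EE\zeta_{S\cup P}^2=\frac{\Delta^2}4+\frac{(D-\Delta)^2}{12}+\sum_{i\notin P}\frac{D_i^2}6.
\]
Thus
\[
\bar c(L)=\frac{(L-H/2)^{n-1}\Delta}{2(n-1)!}+\frac{L^{n-2}}{(n-2)!}\Big(\sum_{i\in P}\frac{D_i(D+D_i)}{12}-\frac{\Delta^2}6\Big)+O(m^{n-3}),
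\]
which is the assertion.
\end{proof}

\subsection{Flag ideals near the boundary}

\begin{lemma}\label{lem: gain}
We have $a_Z=O(v/m^{n-1})$. The number $\Gamma\coloneqq nv-v'(L)$ satisfies
\[
\Gamma\geq\frac vn\qquad\text{and}\qquad\Gamma\geq\sum_Za_Z\frac{L^{n-1}Z}{2(n-1)!}-O(v/m).
\]
\end{lemma}
\begin{proof}
The bound $\Gamma\geq v/n$ is Lemma~\ref{lem: energy}(3). For rational $s>0$, let $I_{q,s}$ be the coefficient of $t^{qs}$ in $\fa^q$. These ideals form a finitely generated graded family, and $qL\otimes I_{q,s}$ is globally generated. For $q$ sufficiently divisible, let $qP_s$ be the free part of this linear system on the blowup of $I_{q,s}$. Apply \eqref{eq: limit} on $Y$ and on a very general member of $|L|$. We get
\[
v=\int_0^\infty\frac{L^n-P_s^n}{n!}\,ds,\qquad v'(L)=\int_0^\infty\frac{L^n-LP_s^{n-1}}{(n-1)!}\,ds,
\]
where the integrands are monotone and are extended to real $s$. Put $u(s)=1-P_s^n/L^n$. The Khovanskii--Teissier inequality says that $LP_s^{n-1}\geq(1-u)^{1-1/n}L^n$. Hence
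\[
\Gamma\geq\frac{L^n}{n!}\int_0^\infty u(1-u)\,ds.
\]

In a product $I_{j_1}\cdots I_{j_q}$ with $\sum j_i\leq qs$, at most $qs/a_Z$ factors are nonzero on $Z$. Therefore
\[
u(s)\geq u_0(s)\coloneqq1-\frac1{L^n}\Big(L-\sum_{a_Z>0}(1-s/a_Z)_+Z\Big)^n.
\]
We have $u_0=O(1/m)$ and
\[
\frac{L^n}{n!}\int_0^\infty u_0\,ds=\big(1+O(1/m)\big)\sum_Za_Z\frac{L^{n-1}Z}{2(n-1)!}.
\]
The left side is at most $v$, which bounds $a_Z$. The last inequality follows from $u(1-u)\geq u_0-Cu/m$.
\end{proof}

We next show that if Proposition~\ref{prop: crude} is nearly an equality, then the weight is nearly constant on each boundary component.

\begin{proposition}\label{prop: rigid}
Suppose that $\bar c(L)\leq(1+m^{-1/2})v$. Then for every $S$ and every $i\notin S$,
\[
c_S(L)-c_{S\cup\{i\}}(L)=\sum_{Z\subseteq D_i}a_Z\,h^0(Z,L-D_S)+o(v).
\]
\end{proposition}
\begin{proof}
Call the left side $d_S$. We may argue along a sequence of flag ideals with $m\to\infty$ and $v>0$, passing to subsequences as needed.

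For $l\geq0$, let $\fb_l$ be the flag ideal on $Y$ generated by the weight of the subspace $H^0(L-lD_i)\subseteq H^0(L)$. Let $\fa_l$ be the flag ideal on $D_i$ generated by the quotient weight on $H^0(D_i,L-lD_i)$. In particular $\fa_0=\fa|_{D_i}$. Put
\[
v_l=v(L-lD_i,\fb_l),\qquad g_l=v\big((L-lD_i)|_{D_i},\fa_l\big).
\]

Let $S$ now be random and let $S'=S\setminus\{i\}$. This is the random set of Setting~\ref{setting} for the boundary $D-D_i$, both on $Y$ and on $D_i$. Put $e=\EE[1_{i\notin S}\,d_{S'}]$. Restriction to $D_i$ shows that $d_{S'}$ is at least the number $c_{S'}$ computed for $\fa_0$ on $D_i$. Given $\tau$, that number is independent of $1_{i\notin S}$, and both have conditional expectations that increase with $\tau$. Chebyshev's sum inequality and Proposition~\ref{prop: crude} give
\begin{equation}\label{eq: top}
e\geq\big(\tfrac12-o(1)\big)g_0.
\end{equation}
Fix $N$ and filter by the order of vanishing along $D_i$. Proposition~\ref{prop: crude}, on $D_i$ and on $Y$, gives
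\begin{equation}\label{eq: layers}
\bar c(L)\geq e+(1-o(1))(g_1+\dots+g_{N-1}+v_N).
\end{equation}
So we may assume that $g_l/v\to\gamma_l$ for every $l$, and then $\sum\gamma_l\leq2$.

On the other hand, $\sO(-D_i)\,\fb_{l+1}\subseteq\fb_l$. So Lemma~\ref{lem: slice}, applied to $\fb_l$ with $y=1$, gives
\[
v_l-v_{l+1}\leq\int_0^1v\big((L-(l+s)D_i)|_{D_i},\fa_l^{1-s}\fa_{l+1}^s\big)\,ds.
\]
By Lemma~\ref{lem: energy}(2), we may replace all these polarizations on $D_i$ by $(m+\lfloor\sqrt m\rfloor)H$ at the cost of $o(v)$. We compute $\II$ with this polarization. Lemma~\ref{lem: energy}(1) yields
\[
v\leq\frac{g_0}2+g_1+\dots+g_{N-1}+\frac{g_N}2+v_N-c_{n-1}\sum_{l<N}\II(\fa_l,\fa_{l+1})+o(v).
\]
Comparing with \eqref{eq: layers} and using the hypothesis, we get
\[
\Big(e-\frac{g_0}2\Big)+c_{n-1}\sum_{l<N}\II(\fa_l,\fa_{l+1})\leq\frac{\gamma_N}2v+o(v).
\]
Since $\gamma_N\to0$, this and \eqref{eq: top} show that $e=g_0/2+o(v)$, and that $\II(\fa_l,\fa_{l+1})=o(v)$ for each $l$.

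By Lemma~\ref{lem: energy}(4), $\II(\fa_0,\fa_N)=o(v)$ for each $N$. One more application gives
\[
\II(\fa_0,(1))\leq C_{n-1}\II(\fa_N,(1))+o(v)\leq nC_{n-1}\gamma_Nv+o(v).
\]
Thus $\II(\fa_0,(1))=o(v)$. Applying Lemma~\ref{lem: energy}(3) to $t^{-a_Z}\fa|_Z$ for each $Z\subseteq D_i$, we conclude that
\[
2e=g_0+o(v)=\sum_{Z\subseteq D_i}a_Z\frac{L^{n-1}Z}{(n-1)!}+o(v).
\]
But $2e$ is an average of the $d_{S'}$ with fixed positive coefficients, and each $d_{S'}$ is at least $\sum a_Zh^0(Z,L-D_{S'})$. So each of these inequalities is an equality up to $o(v)$.
\end{proof}

\subsection{Proof of the inequality}

\begin{proof}[Proof of Theorem~\ref{thm: log LM}]
For a class $A$, put $b_i(A)=\sum_{Z\subseteq D_i}a_Z\,A\,L^{n-2}Z/(n-2)!$. We claim that
\begin{equation}\label{eq: first order}
\bar c(L)\geq v-\tfrac12v'(H)+\sum_ib_i\Big(\frac{D+D_i}{12}\Big)-o(v/m).
\end{equation}
The right side is $v+O(v/m)$ by Lemma~\ref{lem: gain}. So we may assume the hypothesis of Proposition~\ref{prop: rigid}. In particular $c(L)=O(v)$.

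Let $A$ be one of the finitely many very ample values of $A_{\xi,S}$, and let $G\in|A|$ be general. Denote by $c^G_S$ and $\bar c^{\,G}$ the numbers attached to $(G,D|_G)$, $L|_G$ and $\fa|_G$. The equation of $G$ is a nonzerodivisor modulo each $I_j$, so
\begin{equation}\label{eq: restrict}
c_S(L)\geq c_S(L-A)+c_S^G.
\end{equation}

Let $i\notin S$, and let $Z_j$ be the union of the components $Z\subseteq D_i$ with $a_Z\leq j$. The sections of weight at most $j$ in $H^0(L-D_S)$ restrict on $D_i$ to a subspace $U_j\subseteq H^0(Z_j,L-D_S)$. Proposition~\ref{prop: rigid} says that $\sum_j\codim U_j=o(v)$. The corresponding space for $G$ lies between $U_j|_G$ and $H^0(G\cap Z_j,L-D_S)$. By Lemma~\ref{lem: Green} on $Z_j$, its codimension is at most $(C/m)\codim U_j$. Therefore
\[
c_S^G-c^G_{S\cup\{i\}}=b_i(A)+o(v/m).
\]
So $c_S^G$ is an affine function of the indicator vector of $S$, up to $o(v/m)$. By Proposition~\ref{prop: crude} and Remark~\ref{rmk: generic}, its mean satisfies $\bar c^{\,G}\geq v'(A)-O(v/m^2)$. Hence
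\[
c_S^G\geq v'(A)+\sum_i(1_{i\notin S}-\tfrac12)\,b_i(A)-o(v/m).
\]
Insert this in \eqref{eq: restrict} and take the expectation over $(S,A)$. Proposition~\ref{prop: sharp} and \eqref{eq: moments} give \eqref{eq: first order}, since the two terms $\frac12v'(B)$ cancel.

Finally, $v'(H)=(nv-\Gamma)/m$. For small $\eta>0$, bound $\eta\Gamma$ by the first inequality of Lemma~\ref{lem: gain} and $(1-\eta)\Gamma$ by the second. Since $D_i|_Z=Z|_Z$ for $Z\subseteq D_i$, the theorem follows with $\delta=\eta/(4n)$.
\end{proof}

\section{Stability of normal crossing varieties}

\subsection{Ordering the components at random}
Let $X=\bigcup Y_b$ be as in the introduction, and let $L=mK$. Give $Y_b$ the boundary $D$ whose parts are the nonempty intersections $Y_b\cap Y_{b'}$. Then $K|_{Y_b}=K_{Y_b}+D$.

Let $Z\subseteq Y_b\cap Y_{b'}$ be a double component, and let $\Theta$ be the divisor cut on $Z$ by the remaining components. Then $T^1|_Z=N_{Z/Y_b}+N_{Z/Y_{b'}}+\Theta$ by \cite{Friedman}. Hence
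\begin{equation}\label{eq: theta}
\theta(Z)=\theta_{Y_b}(Z)+\theta_{Y_{b'}}(Z).
\end{equation}

Label the components by independent uniform numbers in $[0,1]$, and list them in decreasing order of labels. The ideals of the initial unions filter $\sO_X$ with graded pieces $\sO_{Y_b}(-D_S)$, where $S$ indexes the earlier neighbors of $Y_b$. This $S$ has the law of Setting~\ref{setting}. So if a weight $h$ on $H^0(L)$ generates $\fa$, then
\begin{equation}\label{eq: order}
w(H^0(L),h)\geq\sum_b\bar c_b,
\end{equation}
where $\bar c_b$ is the number $\bar c(L)$ for $\fa|_{Y_b}$.

By Riemann--Roch,
\[
\kappa=1-\frac n{2m}+\frac{n(n-1)\chi_2(X)}{m^2K^n}+O(m^{-3}).
\]
Since $\EE D_S=D/2$, there are constants $e_b$ such that
\[
\EE\,h^0(Y_b,L-D_S)-\kappa\frac{L^nY_b}{n!}=\frac{m^{n-2}}{(n-2)!}\big(e_b+O(1/m)\big).
\]
For numbers $\mu_b$ and $a_Z$, indexed by the components and the double components, define
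\[
\Phi(\mu,a)\coloneqq\sum_be_b\mu_b+\sum_b\sum_{Z\subset Y_b}(a_Z-\mu_b)\,\theta_{Y_b}(Z).
\]

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm A}]
We begin with (2). Let $h=h_\fa$ for $\fa=(I_{X'},t)$. Then $w(H^0(L),h)=h^0(X',L)$, and $K_{X'}=K-\Delta$. The ideal $\fa$ restricts to $(t)$ on $X'$ and to $(\sO(-\Delta),t)$ on $X''$. The first formula of Lemma~\ref{lem: model} and the expansion of $\kappa$ give
\begin{equation}\label{eq: beta}
\Ch(h)=\frac{m^{n-2}}{(n-2)!}\,\beta(X')+O(m^{n-3}).
\end{equation}
If $Z$ meets no third component, take $\fa=(I_Z,t)$ instead. Then $K_Z=K|_Z$, and the same computation gives \eqref{eq: beta} with $\theta(Z)$ in place of $\beta(X')$. Theorem~\ref{thm: HM} now proves (2).

For $\fa=(I_{X'},t)$, equality holds in \eqref{eq: order}, because both sides are $h^0(X,L)-h^0(X'',L-\Delta)$. Let $\mathbf 1_{X'}$ be the vector $(\mu,a)$ that is $1$ on the components and double components contained in $X'$, and $0$ on the others. Comparing \eqref{eq: beta} with the second formula of Lemma~\ref{lem: model}, we see that
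\[
\Phi(\mathbf 1_{X'})=\beta(X').
\]
By \eqref{eq: theta}, $\Phi$ takes the value $\theta(Z)$ on the coordinate vector of $a_Z$.

Now assume the hypothesis of (1). Consider the nonnegative vectors $(\mu,a)$ with $\min\mu_b=0$ and $a_Z\geq\mu_b$ whenever $Z\subset Y_b$. Decomposing $\mu$ into its level sets writes each of them as a nonnegative combination of the $\mathbf 1_{X'}$ and the coordinate vectors of the $a_Z$. So there is $\epsilon_0>0$ such that
\[
\Phi(\mu,a)\geq\epsilon_0\|(\mu,a)\|
\]
on all of them.

Let $h$ be a weight as in Theorem~\ref{thm: HM}, and let it generate $\fa$. Let $\mu_b$ and $a_Z$ be the least $j$ for which $I_j$ is nonzero on $Y_b$ and on $Z$, respectively. This is a vector of the kind just considered. Write $\fa|_{Y_b}=t^{\mu_b}\fa_b$ and $v_b=v(L|_{Y_b},\fa_b)$. Then
\[
v(L,\fa)=\sum_b\Big(\mu_b\frac{L^nY_b}{n!}+v_b\Big),
\]
and $\bar c_b$ is $\mu_b\,\EE h^0(Y_b,L-D_S)$ plus the averaged colength of $\fa_b$. Apply Theorem~\ref{thm: log LM} to each $\fa_b$, with $\epsilon$ small compared with $\epsilon_0$. By \eqref{eq: order}, for $m\gg0$,
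\[
\Ch(h)\geq\frac{m^{n-2}}{(n-2)!}\cdot\frac{\epsilon_0}2\|(\mu,a)\|+\frac\delta{2m}\sum_bv_b.
\]
The right side is positive unless all $\mu_b$ and $v_b$ vanish. In that case $v(L,\fa)=0$ and $\Ch(h)=w(H^0(L),h)>0$. The bound on $m$ does not depend on $h$, so (1) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm B}]
The first order deformation of $X$ inside $\mathcal X$ gives a section of $T^1$. It is nonzero at the generic point of each $Z$, because $\mathcal X$ is smooth there. So $T^1|_Z$ is effective and $\theta(Z)>0$, and (1) follows from Theorem~\ref{thm A}(1).

The general fibers are asymptotically Chow stable by \cite{Donaldson}. The main theorem of \cite{WX} says that in this situation any asymptotically Chow semistable limit is isomorphic to the stable limit $X$, with its pluricanonical polarization. Thus (2) follows from Theorem~\ref{thm A}(2).
\end{proof}

\section{Examples}

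\subsection{Hypersurfaces}

\begin{proposition}\label{prop: hypersurface}
Let $n\geq2$ and let $X\subset\PP^{n+1}$ be a simple normal crossing hypersurface of degree $e\geq n+3$. Then $(X,mK_X)$ is Chow stable for $m\gg0$.
\end{proposition}
\begin{proof}
Put $N=n+2$ and $k=e-N$, so that $K=\sO(k)$. Since $T^1=\sO(e)$ on each $Z$, we have $\theta(Z)>0$. If $X'$ has degree $a$, then
\[
\chi_2(X')=k^{n-2}a\Big(\frac{(N-a)^2}8+\frac{a^2-N}{24}\Big).
\]
With $b=e-a$, we have $K^{n-1}\Delta=k^{n-1}ab$ and $K^{n-2}\Delta^2=k^{n-2}a^2b$. Hence
\[
\beta(X')=k^{n-2}ab\Big(\frac e{12}+\frac k{4(n-1)}\Big)>0.\qedhere
\]
\end{proof}

\subsection{Surfaces}
For $n=2$, the condition $\beta(X')>0$ reads
\[
\frac{K^2\cdot X'}{K^2\cdot X}\,\chi(\sO_X)-\chi(\sO_{X'})<\frac{K\cdot\Delta}2+\frac{\Delta^2}6.
\]
So $\chi$ must be shared among the components nearly in proportion to $K^2$.

\begin{example}
Let $C_1$ be an elliptic curve, and let $\mathcal B$ be the blowup of $C_1\times\mathbb A^1$ at a point over $0$. Its special fiber is $C_1\cup C_2$ with $C_2\cong\PP^1$. Take a line bundle $\mathcal N$ on $\mathcal B$ of degree $4$ on each $C_i$. Let $\mathcal X$ be the double cover of $\mathcal B\times\PP^1$ branched along a general member of $|2\mathcal N\boxtimes\sO(6)|$.

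Near $0$ this is a semistable degeneration with relatively ample canonical class. Its special fiber is $Y_1\cup Y_2$, glued along a curve $\Delta$ of genus two with $\Delta^2=0$. The double cover formulas give
\[
K^2Y_1=20,\quad K^2Y_2=12,\quad\chi(\sO_{Y_1})=8,\quad\chi(\sO_{Y_2})=7,\quad\chi(\sO_X)=16.
\]
Thus $\beta(Y_1)=8-10+1=-1$, and the family has no asymptotically Chow semistable limit. Taking the product with a smooth canonically polarized variety $W$ multiplies $\Ch(h)$ by $h^0(mK_W)$. This gives such families in every dimension $n\geq2$.
\end{example}

The main case that Theorem~\ref{thm A} leaves open is the following.

\begin{question}
Suppose that a double component $Z$ with $\theta(Z)<0$ meets other components. Which correction terms, supported on the triple locus, give a necessary and sufficient criterion?
\end{question}

\end{document}
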